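\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=28mm]{geometry}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\Eb{{\mathbf E}}
\def\W{{\mathbb W}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\NN{{\mathcal N}}
\def\XX{{\mathcal X}}
\def\ZZ{{\mathcal Z}}
\def\eps{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The $\phi^4_3$ model with quenched disorder]{Continuum Limit of the Three-Dimensional $\phi^4$ Model with Quenched Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lattice $\phi^4$ model on the three-dimensional torus with independent random conductances, couplings and masses converges almost surely to the $\Phi^4_3$ measure with homogenized parameters. Neither the disorder nor the coupling has to be small. The only counterterm is a single deterministic number, given explicitly by expectations of the random Green's function. The proof rests on a scale decomposition of the Green's function that is adapted to the conductances and permits the removal of the ultraviolet cutoff at an algebraic rate, uniformly in the medium. The divergent site-to-site fluctuations of the mass are absorbed by a corrector and leave only a deterministic shift.
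\end{abstract}
\maketitle

\section{Introduction}
On the discrete three-dimensional torus $\Lambda$ of mesh size $\eps$, we consider the Gibbs measure
\begin{equation}\label{e:model}
\nu_\eps(d\phi)\propto\exp\Big(-\int\tfrac12a|\nabla\phi|^2-\int\big[\tfrac12(m_\eps+\eps^{-1}\eta)\phi^2+\lambda\phi^4\big]\Big)\prod_{x\in\Lambda}d\phi(x)
\end{equation}
with random conductances $a$ on the edges and random coefficients $\lambda$, $\eta$ on the sites. The disorder is quenched, that is, $\nu_\eps$ is normalized for each realization. The number $m_\eps$ plays the role of a temperature and is the only parameter that may be tuned. Without disorder, a suitable divergent choice of $m_\eps$ produces a non-Gaussian continuum limit, the $\Phi^4_3$ measure \cite{GJ,Park,BFS,HM,GH}. The corresponding dynamics also governs a large class of translation invariant microscopic models \cite{HX}. The question is whether this limit persists in a disordered medium.

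The closest earlier results concern periodic media. Homogenization of two-dimensional models was established by Hairer and Singh \cite{HS1} and by Chen and Xu \cite{CX}, and that of the $\Phi^4_3$ equation by Hairer and Singh \cite{HS2}. In three dimensions the counterterms are functions that oscillate with the coefficient. Random media have been treated in two dimensions for a white noise potential, with a renormalization that depends on the realization \cite{BDZ,EMR}, and it is known that deterministic counterterms can fail for singular equations with random coefficients \cite{CS}. For \eqref{e:model}, the counterterm suggested by these works is $-12\lambda(x)G(x,x)$ to leading order, where $G$ is the random Green's function. It varies from site to site by $\eps^{-1}$, which is the size of its mean. Subtracting it amounts to adjusting the temperature at each site to the disorder. To our knowledge, the continuum limit of \eqref{e:model} was not known. We prove that no such adjustment is needed. There is a deterministic $m_\eps$, see \eqref{e:mass}, such that
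\[
\nu_\eps\longrightarrow\Phi^4_3(\bar a,\bar\lambda,m)\qquad\text{almost surely},
\]
where $\bar a$ is the homogenized conductance and $\bar\lambda$ is the mean coupling (see Theorem~\ref{t:main}).
\medskip

The proof starts from a decomposition of the Green's function into scales, which is adapted to the conductances and obeys the same bounds for every realization (see Section~\ref{s:scales}). The variational method of Barashkov and Gubinelli \cite{BG} then controls the measure with cutoff $T$ up to powers of $\log T$ (see Section~\ref{s:stability}). We make no attempt to remove these logarithms, and this spares us paraproducts and any regularity of the medium. Instead, we differentiate the Laplace transform with respect to $T$. The derivative is governed by the defect in the Polchinski equation \cite{BBD}, whose fluctuations decay algebraically and hence absorb the logarithms (see Section~\ref{s:cutoff}).

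This argument requires site-dependent counterterms. Their deviation from a constant is a random potential of amplitude $\eps^{-1}$. We move it into the conductances by an exponential transform as in \cite{HL}, and we show by the sensitivity calculus of stochastic homogenization \cite{GO,MO} that the remaining mass is self-averaging (see Sections~\ref{s:averaging} and~\ref{s:limit}).
\medskip

We now fix the setting. Let $\eps=1/N$ with an integer $N\geq3$, and let $\Lambda:=(\eps\Z/\Z)^3$. The symbol $\int$ stands for $\eps^3\sum$ over sites or edges. Norms $\|\cdot\|_p$, the inner product $\langle\cdot,\cdot\rangle$ and integral kernels refer to this measure. Functions on $\Lambda$ are identified with piecewise constant functions on $\T^3$. With the difference quotient $\nabla$ along edges, we set $L_a:=\nabla^*a\nabla+1$.

Let $(a_e)$ be i.i.d.\ on the edges of $\Z^3$ and let $(\lambda_z,\eta_z)$ be i.i.d.\ on the sites, independently of $(a_e)$. We denote the expectation by $\E$ and assume, for some $\vartheta\geq1$, that
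\[
\vartheta^{-1}\leq a_e\leq\vartheta,\qquad\vartheta^{-1}\leq\lambda_z\leq\vartheta,\qquad|\eta_z|\leq\vartheta,\qquad\E\eta_z=0.
\]
For $z\in\{0,\ldots,N-1\}^3$, the site $\eps z\in\Lambda$ and the three edges that leave it in the positive directions inherit the corresponding variables. The law of the disorder is then invariant under the translations of $\Lambda$. Put $\bar\lambda:=\E\lambda_0$. By qualitative homogenization \cite{Kun,Koz}, there is a deterministic $\bar a\in[\vartheta^{-1},\vartheta]$ such that, almost surely,
\begin{equation}\label{e:hom}
L_a^{-1}\to(1-\bar a\Delta)^{-1}\quad\text{strongly in }L^2(\T^3).
\end{equation}
Here $L_a^{-1}$ acts on cell averages. Let $G$ be the kernel of $L_a^{-1}$ and define
\[
\bar q:=12\bar\lambda\,\E G(0,0),\qquad q(x):=12\lambda(x)G(x,x)+\eps^{-1}\eta(x)-\bar q,
\]
so that $\E q=0$. Given $m\in\R$, our choice of the bare mass is
\begin{equation}\label{e:mass}
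m_\eps:=m-\bar q+\E\int\Big[96\lambda(0)\lambda(y)G(0,y)^3+12\lambda(0)G(0,y)^2q(y)+q(0)G(0,y)q(y)\Big]dy.
\end{equation}
Without disorder, $q$ vanishes and \eqref{e:mass} is the usual counterterm.

\section{Coefficient-adapted scale decomposition}\label{s:scales}
In Sections~\ref{s:scales}--\ref{s:cutoff} the medium is deterministic. We fix conductances $A$ and couplings $g$ with values in $[(2\vartheta)^{-1},2\vartheta]$, two functions $r,f$ on $\Lambda$, and a cutoff $T\geq2$. We write $X\lesssim Y$ for $X\leq cY$, and
\[
X\lessapprox Y\quad\text{for}\quad X\leq c\,\DD^MY,\qquad\DD:=1+\log T+\|r\|_\infty+\|f\|_2.
\]
The exponent $M$ is absolute, and $c$ depends only on $\vartheta$ and on the Lebesgue exponents involved. In particular, nothing depends on $\eps$.

Let $L:=L_A$ and $\EE(u):=\langle u,Lu\rangle$, and let $\pi_t$ be the kernel of $\Pi_t:=e^{-L/t^2}$. All we need to know about the medium is the Sobolev inequality and the resulting heat kernel bound \cite{CKS},
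\begin{equation}\label{e:heat}
\|u\|_6^2\lesssim\EE(u),\qquad0\leq\pi_t(x,y)\lesssim t^3,\qquad\int\pi_t(x,y)\,dy=e^{-1/t^2}.
\end{equation}
We decompose $C_\infty:=L^{-1}$ by means of
\[
\dot C_t:=2t^{-3}\Pi_t,\qquad C_t:=\int_0^t\dot C_s\,ds=L^{-1}\Pi_t,\qquad J_t:=\dot C_t^{1/2}.
\]
Then $0\leq C_t(x,y)\lesssim t$, and $\dot C_t$ has norm $\lesssim(1+t)^{-3}$ on every $L^p$. For a path $v=(v_s)_{s\leq T}$ of functions on $\Lambda$, put $\|v\|^2:=\int_0^T\|v_s\|_2^2\,ds$. The function $K=\int_0^TJ_sv_s\,ds$ satisfies
\begin{equation}\label{e:CM}
|\langle\Xi,K\rangle|\leq\langle\Xi,C_T\Xi\rangle^{1/2}\|v\|\quad\text{for all }\Xi,\qquad\EE(K)\leq\|v\|^2.
\end{equation}
The first bound is the Cauchy--Schwarz inequality. The second follows with $\Xi=LK$, since $C_T\leq L^{-1}$.

Regularity at scale $t$ is measured by
\[
[u]_t^2:=\iint\pi_t(x,y)|u(x)-u(y)|^2\,dx\,dy.
\]

\begin{lemma}\label{l:incr}
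Let $t\geq1$. Then $[u]_t^2\leq2\min\{\|u\|_2^2,t^{-2}\EE(u)\}$. For $n\in\{2,3\}$, $\alpha_n:=2-n/2$ and $p_n:=8/(n+4)$, we have
\[
\|(1-\Pi_t)u^n\|_{p_n}\lesssim[u]_t^{\alpha_n}\|u\|_4^{n-\alpha_n}+t^{-2}\|u\|_4^n.
\]
\end{lemma}
\begin{proof}
For every function $w$,
\[
(1-\Pi_t)w(x)=\int\pi_t(x,y)(w(x)-w(y))\,dy+(1-e^{-1/t^2})w(x).
\]
Hence $[u]_t^2\leq2\langle u,(1-\Pi_t)u\rangle$, and the first claim follows from $1-\Pi_t\leq1$ and $1-\Pi_t\leq t^{-2}L$. For the second, take $w=u^n$ and use
\[
|u(x)^n-u(y)^n|\lesssim|u(x)-u(y)|^{\alpha_n}(|u(x)|+|u(y)|)^{n-\alpha_n}.
\]
Then apply Jensen's inequality and H\"older's inequality with $1/p_n=\alpha_n/2+(n-\alpha_n)/4$.
\end{proof}

We call a symmetric kernel $k$ a \emph{line of scale} $t\geq1$ if $0\leq k\lesssim t$ and $\sup_x\int k(x,y)\,dy\lesssim t^{-2}$. By \eqref{e:heat}, $t^{-2}\pi_t$ is such a line. Splitting $\int_0^T\dot C_s\,ds$ dyadically shows that $C_T$ is a sum of $O(\log T)$ lines of scale at most $T$.

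A \emph{diagram} is a connected multigraph of bounded size without loops, with degrees at most four and without a fourfold edge. Each edge carries a sum of $O(\log T)$ lines of scale at most $T$. The \emph{value} of the diagram is the product of these kernels, integrated over all vertices but one and maximized over the position of the remaining one. For a connected subgraph $H$ with $E_H$ edges and $V_H$ vertices, set $\omega(H):=E_H-3(V_H-1)$. The next lemma is the classical spanning tree bound \cite{Riv}, which does not need translation invariance.

\begin{lemma}\label{l:diagram}
Every diagram has value $\lessapprox1$. Suppose in addition that a connected set of marked edges carries single lines of scale $t$, and that $\omega(H)\leq-n$ for every connected subgraph $H$ that contains all marked edges. Then the value is $\lessapprox t^{-n}$.
\end{lemma}
\begin{proof}
After expanding the sums, we may assume that each edge $e$ carries one line, of scale $t_e$. Choose a spanning tree greedily in the order of decreasing scales. Bound the lines outside the tree by their suprema and integrate the tree starting from its leaves. For every $\tau$, the tree spans each component of the graph formed by the edges with $t_e>\tau$. Therefore the value is at most a constant times
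\[
\prod_et_e\prod_{e\in\text{tree}}t_e^{-3}=\exp\Big(\int_1^T\sum_H\omega(H)\,\frac{d\tau}\tau\Big),
\]
where $H$ runs through these components. If $V_H=2$, then $E_H\leq3$. If $V_H\geq3$, then $E_H\leq2V_H$. In both cases $\omega(H)\leq0$. For $\tau<t$, one of the components contains all marked edges.
\end{proof}

Let $B$ be a standard Brownian motion in $L^2(\Lambda)$, with expectation $\Eb$. The Gaussian field $W_t:=\int_0^tJ_s\,dB_s$ has covariance $C_t$. Its Wick powers $\W_t^n(x)$, taken with respect to the variance $C_t(x,x)$, are martingales in $t$. We also need
\[
Y_t:=-4\int_0^t\dot C_s(g\W_s^3)\,ds,
\]
and we omit the index $t$ when $t=T$. For random variables in a fixed finite sum of Wiener chaoses, all moments are comparable. We use this without further comment. Minkowski's inequality gives, for $p<\infty$ and $t\leq T$,
\begin{equation}\label{e:moments}
\big(\Eb|\W_t^n(x)|^p\big)^{1/p}\lesssim(1+t)^{n/2},\qquad\big(\Eb|Y(x)-Y_t(x)|^p\big)^{1/p}\lesssim(1+t)^{-1/2}.
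\end{equation}
In particular, all moments of $Y(x)$ are bounded. Since $\Eb\|J_s(g\W_s^3)\|_2^2\lesssim1$, we obtain from \eqref{e:CM}, and from Lemma~\ref{l:incr} applied to $Y_t$ and $Y-Y_t$, that
\begin{equation}\label{e:Y}
\Eb\,\EE(Y_t)\lesssim t,\qquad\Eb[Y]_t^2\lesssim t^{-1}\qquad(1\leq t\leq T).
\end{equation}

Expectations of products of the fields $\W^i$ and $Y$ are bounded by sums over multigraphs. Indeed, each factor $Y(x)$ creates a new vertex with three legs, which is joined to $x$ by $\dot C_s$. Wick's theorem pairs legs of distinct vertices by kernels between $0$ and $C_T$. After bounding these by $C_T$, the integration over $s$ turns $\dot C_s$ into $C_T$ as well.

\section{Stability up to logarithms}\label{s:stability}
Let $\mu_T$ be the law of $W_T$, and let $\wick{\psi^n}$ denote Wick powers with respect to $C_T(x,x)$. Define
\[
\gamma_T(x):=48g(x)\int g(y)C_T(x,y)^3\,dy,\qquad V_T(\psi):=\int\big[g\wick{\psi^4}+\beta\wick{\psi^2}\big],
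\]
where $\beta:=r+\gamma_T$. Lemma~\ref{l:diagram} shows $\|\beta\|_\infty\lessapprox1$. We study
\[
\nu_T^f:=\frac{e^{-V_T+\langle f,\cdot\rangle}}{\ZZ_T(f)}\,\mu_T,\qquad\Psi_{T,r}(f):=\log\frac{\ZZ_T(f)}{\ZZ_T(0)},
\]
where $\ZZ_T(f)$ is the normalizing constant. These definitions also make sense for $T=\infty$, and $\Psi_{T,r}(f)\to\Psi_{\infty,r}(f)$ as $T\to\infty$ because $\Lambda$ is finite. The measure $\nu_\infty^0$ has a Lebesgue density proportional to
\begin{equation}\label{e:infty}
\exp\Big(-\tfrac12\EE(\psi)-\int g\psi^4-\int\big(r+\gamma_\infty-6gC_\infty(x,x)\big)\psi^2\Big).
\end{equation}

A \emph{control} is a process $v$ with $\Eb\|v\|^2<\infty$ that is adapted to a filtration for which $B$ is a Brownian motion. Following \cite{BG}, we associate with it
\[
u_s:=v_s-4J_s(g\W_s^3),\qquad K:=\int_0^TJ_sv_s\,ds,\qquad\psi:=W+Y+K,
\]
so that $\psi=\int_0^TJ_s(dB_s+u_s\,ds)$. Its cost is $\NN:=\|v\|^2+\|K\|_4^4$. We use F\"ollmer's representation of the entropy in the form of \cite{Leh}:
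\begin{enumerate}
\item[(F1)] For every control, the law of $\psi$ has entropy at most $\frac12\Eb\|u\|^2$ relative to $\mu_T$.
\item[(F2)] Every probability measure of finite entropy relative to $\mu_T$ is the law of $\psi$ for some control, on some probability space, for which equality holds in (F1).
\end{enumerate}

\begin{lemma}\label{l:energy}
There is a number $e_T$ such that every control with $\Eb\NN<\infty$ satisfies
\[
\Big|\Eb\big[V_T(\psi)+\tfrac12\|u\|^2\big]-e_T-\Eb\Big[\tfrac12\|v\|^2+\int gK^4\Big]\Big|\lessapprox(1+\Eb\NN)^{7/8}.
\]
\end{lemma}
\begin{proof}
With $Z:=Y+K$, we have
\[
V_T(\psi)=V_T(W)+4\langle g\W^3,Z\rangle+\int\big[g(6\W^2Z^2+4WZ^3+Z^4)+\beta(2WZ+Z^2)\big].
\]
The first term has mean zero. Since $\W_s^3$ is a martingale and $Z=\int_0^TJ_su_s\,ds$,
\[
\Eb\big[4\langle g\W^3,Z\rangle+\tfrac12\|u\|^2\big]=e_T+\tfrac12\Eb\|v\|^2,\qquad e_T:=-8\,\Eb\int_0^T\|J_s(g\W_s^3)\|_2^2\,ds.
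\]
The last integral in the expansion equals $\int gK^4+\sum_{n=0}^3\langle\Xi_n,K^n\rangle$. Each $\Xi_n$ is a linear combination of the monomials below, with deterministic coefficient functions of size $\lessapprox1$:
\begin{align*}
\Xi_0&:\ \W^2Y^2,\ WY^3,\ Y^4,\ WY,\ Y^2,&\Xi_2&:\ \W^2,\ WY,\ Y^2,\ 1,\\
\Xi_1&:\ \W^2Y,\ WY^2,\ Y^3,\ W,\ Y,&\Xi_3&:\ W,\ Y.
\end{align*}
Both $|\Eb\int\Xi_0|$ and $\Eb\langle\Xi_1,C_T\Xi_1\rangle$ are bounded by sums of diagrams and are therefore $\lessapprox1$. Together with \eqref{e:CM}, this settles the terms $n=0$ and $n=1$.

Let $n\in\{2,3\}$ and $1\leq t\leq T$. The moment $\Eb|\Pi_t\Xi_n(x)|^2$ is bounded by $t^4$ times a sum of diagrams in which $x$ has degree two. It is joined by two marked lines $t^{-2}\pi_t$ to two vertices of degree at most $5-n$. A subgraph $H$ that contains both marked edges has $V_H\geq3$ and
\[
2E_H\leq2+2(5-n)+4(V_H-3).
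\]
Hence $\omega(H)\leq3-V_H-n\leq-n$, and Lemma~\ref{l:diagram} gives $\Eb|\Pi_t\Xi_n(x)|^2\lessapprox t^{4-n}$. Write $p:=p_n$ and let $p'$ be its dual exponent. Using also \eqref{e:moments}, we obtain
\[
\big(\Eb\|\Pi_t\Xi_n\|_{p'}^{p'}\big)^{1/p'}\lessapprox t^{\alpha_n},\qquad\big(\Eb\|\Xi_n\|_{p'}^{p'}\big)^{1/p'}\lessapprox T^{\alpha_n}.
\]
On the other hand, Lemma~\ref{l:incr} and \eqref{e:CM} yield
\[
\|K^n\|_p+t^{\alpha_n}\|(1-\Pi_t)K^n\|_p\lesssim(1+\NN)^{1/p}.
\]
Let $t_j:=2^{j/2}$ and let $t_\ell$ be the largest of these numbers that does not exceed $T$. Since $\Pi_{t_{j-1}}=\Pi_{t_j}^2$,
\[
\langle\Xi_n,K^n\rangle=\langle\Pi_1\Xi_n,K^n\rangle+\sum_{j=1}^\ell\langle\Pi_{t_j}\Xi_n,(1-\Pi_{t_j})K^n\rangle+\langle\Xi_n,(1-\Pi_{t_\ell})K^n\rangle.
\]
H\"older's inequality now gives $\Eb|\langle\Xi_n,K^n\rangle|\lessapprox(1+\Eb\NN)^{1/p}$, and $1/p\leq7/8$.
\end{proof}

\begin{lemma}\label{l:coupling}
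Let $\BB$ be a Borel set with $P:=\nu_T^f(\BB)>0$. There is a control such that $\psi$ has law $\nu_T^f(\,\cdot\mid\BB)$ and $\Eb\NN\lessapprox1+\log(1/P)$.
\end{lemma}
\begin{proof}
Note that $\Eb\langle f,W+Y\rangle=0$. The Gibbs variational principle, (F1) and Lemma~\ref{l:energy} with $v=0$ show
\[
-\log\ZZ_T(f)\leq e_T+c\DD^M.
\]
The conditioned measure has finite entropy and finite moments, so (F2) provides a control with $\Eb\NN<\infty$. By the explicit form of the density,
\[
\Eb\big[V_T(\psi)+\tfrac12\|u\|^2\big]=\Eb\langle f,K\rangle-\log\ZZ_T(f)+\log(1/P).
\]
Lemma~\ref{l:energy} thus implies
\[
\Eb\NN\lesssim\|f\|_2(\Eb\NN)^{1/4}+\DD^M(1+\Eb\NN)^{7/8}+\log(1/P),
\]
and Young's inequality completes the proof.
\end{proof}

\section{Removal of the cutoff}\label{s:cutoff}
Gaussian expectations solve the heat equation with diffusion matrix $\dot C_T$, and Wick powers solve the corresponding backward equation. Set $k:=\frac T2\dot C_T=T^{-2}\Pi_T$, and let $F(\psi):=4g\wick{\psi^3}+2\beta\psi$ be the gradient of $V_T$. Then
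\begin{equation}\label{e:flow}
T\partial_T\log\ZZ_T(f)=\int\big(R-2\langle f,kF\rangle+\langle f,kf\rangle\big)\,d\nu_T^f,
\end{equation}
where
\[
R(\psi):=\langle F(\psi),kF(\psi)\rangle-\int T\partial_T\gamma_T\,\wick{\psi^2}.
\]
We show that $R$ is almost constant under $\nu_T^f$. Throughout this section, $\XX$ denotes a nonnegative function of the path $B$ with $(\Eb\XX^p)^{1/p}\lessapprox1$ for all $p<\infty$. It may change from line to line.

\begin{lemma}\label{l:lipschitz}
Almost surely, all paths $v$ and $K=\int_0^TJ_sv_s\,ds$ satisfy
\begin{align*}
|R(W+Y+K)-R(W+Y)|&\leq\XX T^{-1/6}(1+\|v\|)^6,\\
\|F(W+Y+K)\|_2&\leq\XX T^{3/2}(1+\|v\|)^3.
\end{align*}
\end{lemma}
\begin{proof}
Let $Z$ be either $Y$ or $Y+K$. By \eqref{e:heat}--\eqref{e:Y} and Lemma~\ref{l:incr},
\begin{equation}\label{e:Z}
\|Z\|_6+t^{1/2}[Z]_t\leq\XX(1+\|v\|)\qquad\text{for }t\in\{T^{1/3},T\}.
\end{equation}
We call a term negligible if it is bounded by $\XX T^{-1/2}(1+\|v\|)^6$. Write $F(W+Z)=F_0+F_1+F_2+F_3$ with
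\[
F_0:=4g\W^3,\quad F_1:=12g\W^2Z,\quad F_2:=12gWZ^2+2\beta W,\quad F_3:=4gZ^3+2\beta Z.
\]
H\"older's inequality gives $\|F_i\|_2\leq\XX T^{(3-i)/2}(1+\|v\|)^i$, which proves the second claim. Since $k$ has norm at most $T^{-2}$, the terms $\langle F_i,kF_j\rangle$ with $i+j\geq3$ are negligible.

The kernel $\kappa(x,y):=g(x)k(x,y)g(y)$ is a line of scale $T$. With $\varsigma(x,y):=288\,\kappa(x,y)C_T(x,y)^2$, we have
\[
T\partial_T\gamma_T(x)=\int\varsigma(x,y)\,dy,\qquad0\leq\varsigma\lesssim\pi_T.
\]
Moreover,
\[
\langle F_1,kF_1\rangle=144\langle\W^2\,\kappa\W^2,Z^2\rangle-72\iint\kappa(x,y)\W^2(x)\W^2(y)(Z(x)-Z(y))^2,
\]
where $\kappa$ acts as an integral operator on the factor to its right. The double integral is $\lesssim T^{-2}\|\W^2\|_6^2[Z]_T\|Z\|_6$ in modulus and hence negligible. Up to negligible terms, we therefore have
\begin{equation}\label{e:Rexp}
R(W+Z)=\Theta_0+\langle\Theta_1,Z\rangle+\langle\Theta_2,Z^2\rangle,
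\end{equation}
where $\Theta_0$ does not depend on $Z$ and
\[
\Theta_1:=96\,\W^2\,\kappa\W^3-2W\,T\partial_T\gamma_T,\qquad\Theta_2:=96\,W\kappa\W^3+144\,\W^2\,\kappa\W^2-T\partial_T\gamma_T.
\]

Expand these products by Wick's theorem. The double contraction in $\W^2(x)\W^2(y)$ is $2C_T(x,y)^2$, and it cancels the last term of $\Theta_2$. The double contraction in $\W^2(x)\W^3(y)$ is $6C_T(x,y)^2W(y)$, so that
\[
\Theta_1(x)=\Theta_1'(x)-2\int\varsigma(x,y)(W(x)-W(y))\,dy.
\]
Both $\Theta_1'$ and $\Theta_2$ are linear combinations of terms
\[
\Theta(x)=\int\kappa(x,y)C_T(x,y)^l\,\wick{W(x)^iW(y)^j}\,dy,\qquad l\leq1,\quad i+l\leq2,\quad j+l\leq3.
\]
Let $k'$ be $C_T$ or $t^{-2}\Pi_t$ with $1\leq t\leq T$. Then $\Eb\langle\Theta,k'\Theta\rangle$ is a sum of diagrams with four vertices. Mark one of the two edges $\kappa$, and let $H$ contain it. If $V_H=2$, then $E_H\leq1+l\leq2$. If $V_H=3$, then $E_H\leq5$, because the diagram is connected. If $V_H=4$, then $E_H\leq8$. In all cases $\omega(H)\leq-1$, and Lemma~\ref{l:diagram} yields
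\[
\Eb\langle\Theta_1',C_T\Theta_1'\rangle\lessapprox T^{-1},\qquad\Eb\|\Pi_t\Theta_2\|_2^2\leq\Eb\langle\Theta_2,\Pi_t\Theta_2\rangle\lessapprox t^2T^{-1}.
\]

By \eqref{e:CM}, symmetrization in $x$ and $y$, and Lemma~\ref{l:incr}, the term
\[
|\langle\Theta_1,K\rangle|\lesssim\langle\Theta_1',C_T\Theta_1'\rangle^{1/2}\|v\|+[W]_T[K]_T\leq\XX T^{-1/2}\|v\|
\]
is negligible. Next, $\|\Theta_2\|_4\leq\XX$ by \eqref{e:moments}. With $t=T^{1/3}$, Lemma~\ref{l:incr} and \eqref{e:Z} give
\begin{align*}
|\langle\Theta_2,Z^2\rangle|&\leq\|\Pi_t\Theta_2\|_2\|Z\|_4^2+\|\Theta_2\|_4\|(1-\Pi_t)Z^2\|_{4/3}\\
&\leq\XX\big(tT^{-1/2}+t^{-1/2}\big)(1+\|v\|)^2=2\XX T^{-1/6}(1+\|v\|)^2.
\end{align*}
It remains to subtract the two instances of \eqref{e:Rexp}, whereupon $\Theta_0$ and $\langle\Theta_1,Y\rangle$ cancel.
\end{proof}

The terms that have just cancelled need not be estimated separately. As in \cite{LOTT}, a spectral gap inequality takes care of them.

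\begin{lemma}\label{l:variance}
The number $\bar R:=\Eb R(W+Y)$ satisfies $\Eb|R(W+Y)-\bar R|^2\lessapprox T^{-1/3}$.
\end{lemma}
\begin{proof}
The map $\tau\mapsto R(W+Y+\tau K)$ is a polynomial of degree at most six. Hence Lemma~\ref{l:lipschitz} bounds its derivative at zero by $\XX T^{-1/6}\|v\|$.

Now shift $B$ in the Cameron--Martin direction $\int_0^\cdot v_s\,ds$. The derivative of $W_t$ is $K_t:=\int_0^tJ_sv_s\,ds$. The derivative of $Y$ is $\int_0^TJ_s\tilde v_s\,ds$ with $\tilde v_s:=-12J_s(g\W_s^2K_s)$. Since $\|K_s\|_6\lesssim\|v\|$,
\[
\|\tilde v\|^2\lesssim\|v\|^2\int_0^T(1+s)^{-3}\|\W_s^2\|_3^2\,ds\leq\XX\|v\|^2.
\]
Apply the first paragraph to $v+\tilde v$. It shows that the Malliavin derivative of $R(W+Y)$ has norm at most $\XX T^{-1/6}$. The Gaussian Poincar\'e inequality proves the claim.
\end{proof}

We measure perturbations of the mass in the norm $\|r_1\|_*:=\sup_{w\neq0}|\int r_1w^2|/\EE(w)$.

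\begin{lemma}\label{l:cutoff}
For $2\leq T\leq T'\leq\infty$, we have
\begin{equation}\label{e:cauchy}
|\Psi_{T',r}(f)-\Psi_{T,r}(f)|\lessapprox T^{-1/6}.
\end{equation}
If $\|r_1\|_\infty\lesssim\DD$, then
\begin{equation}\label{e:massdep}
|\Psi_{T,r+r_1}(f)-\Psi_{T,r}(f)|\lessapprox T^3\|r_1\|_*.
\end{equation}
\end{lemma}
\begin{proof}
Let $Q:=R-\bar R-2\langle f,kF\rangle+\langle f,kf\rangle$. By Lemmas~\ref{l:lipschitz} and~\ref{l:variance}, every control satisfies
\[
|Q(\psi)|\leq\XX T^{-1/6}(1+\NN)^3.
\]
The law of $\XX$ does not depend on the control. We turn this into a tail bound by a conditioning argument in the manner of Marton \cite{Mar}. Suppose that $\BB:=\{|Q|>\tau\}$ has measure $P>0$ under $\nu_T^f$, and take the control from Lemma~\ref{l:coupling}. Then $|Q(\psi)|>\tau$ almost surely. With probability at least $1/2$, we also have $\XX\leq4\Eb\XX$ and $\NN\leq4\Eb\NN$. Consequently,
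\[
\tau\lessapprox T^{-1/6}(1+\log(1/P))^3.
\]
Integrating this bound on the quantiles of $|Q|$ gives $\int|Q|\,d\nu_T^f\lessapprox T^{-1/6}$. The constant $\bar R$ does not depend on $f$. Subtracting \eqref{e:flow} for $f=0$ therefore yields $|\partial_T\Psi_{T,r}(f)|\lessapprox T^{-7/6}$, and \eqref{e:cauchy} follows by integration.

The derivative of $\Psi_{T,r+\tau r_1}(f)$ with respect to $\tau\in[0,1]$ is the difference of the expectations of $\int r_1\psi^2$ under $\nu_T^0$ and $\nu_T^f$, both with mass $r+\tau r_1$. We have $\Eb\,\EE(W)=\operatorname{tr}\Pi_T\lesssim T^3$. Hence Lemma~\ref{l:coupling} with $P=1$, \eqref{e:CM} and \eqref{e:Y} show that $\EE(\psi)$ has expectation $\lessapprox T^3$ under these measures. This proves \eqref{e:massdep}.
\end{proof}

\section{Self-averaging of the local mass}\label{s:averaging}
We return to the random medium and put $d(x,y):=|x-y|+\eps$. For a random $X$ and a deterministic $Y$, we write $X\prec Y$ if
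\[
(\E|X|^p)^{1/p}\leq c_{p,\delta}\,\eps^{-\delta}Y\qquad\text{for all }p<\infty\text{ and }\delta>0,
\]
uniformly in all sites and edges involved. This relation is preserved under products and integrals, and it ignores powers of $\log\eps$. It is also preserved under maxima over polynomially many indices.

Let $X^z$ be the value of $X$ after the variables attached to the site $z$ have been resampled, and let $\partial_zX:=X^z-X$. Burkholder's inequality for the Doob martingale of $X$ and Minkowski's inequality show that
\begin{equation}\label{e:ES}
\partial_zX\prec Y(z)\quad\Longrightarrow\quad X-\E X\prec\Big(\eps^{-3}\int Y(z)^2\,dz\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{l:green}
We have $0\leq G(x,y)\lesssim d(x,y)^{-1}$, as well as
\[
\nabla_xG(x,y)\prec d(x,y)^{-2},\qquad\nabla_x\nabla_yG(x,y)\prec d(x,y)^{-3}.
\]
\end{lemma}
\begin{proof}
The first bound follows from the off-diagonal heat kernel estimate \cite{SZ}. It implies the other two when $|x-y|\leq100\eps$.

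Otherwise, let $\ell:=|x-y|/4$. The conductances in the ball $B_\ell(x)$ extend to an i.i.d.\ field on $\eps\Z^3$. Let $G^\infty$ be the Green's function of $\nabla^*a\nabla$ for that field. By \cite[Theorem~1]{MO}, all moments of $d^2\,\nabla G^\infty$ and of $d^3\,\nabla_x\nabla_yG^\infty$ are bounded. Suppose that $L_aU=0$ in $B_\ell(x)$. Choose a cutoff function $\varphi$ that equals one on $B_{\ell/4}(x)$, vanishes outside $B_{\ell/2}(x)$, and satisfies $|\nabla\varphi|\lesssim\ell^{-1}$. With $w:=\nabla_xG^\infty(x,\cdot)$, the discrete product rule gives
\[
\nabla U(x)=\int a\nabla w\,\nabla(\varphi U)=-\int\varphi wU+\int a\nabla\varphi\,(\bar U\nabla w-\bar w\nabla U),
\]
where bars denote averages over the two ends of an edge. By Caccioppoli's inequality, the right-hand side is at most $\ell^{-1}\max_{B_\ell(x)}|U|$ times a factor $\prec1$ that does not depend on $U$. Apply this first to $U=G(\cdot,y)$ and then, using the symmetry of $G$, to $U=\nabla_yG(\cdot,y)$.
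\end{proof}

We introduce the corrector $\chi:=-L_a^{-1}q$ and the local mass $b:=\Gamma+\rho+\sigma$, where
\begin{gather*}
\Gamma(x):=\frac12\sum_{e\ni x}a_e|\nabla\chi(e)|^2,\qquad\rho(x):=12\lambda(x)\int G(x,y)^2q(y)\,dy,\\
\sigma(x):=96\lambda(x)\int\lambda(y)G(x,y)^3\,dy.
\end{gather*}
Let $L_1$ be the operator $L_a$ with $a\equiv1$. Its kernel obeys Lemma~\ref{l:green} as well.

\begin{lemma}\label{l:corrector}
We have $\chi\prec\eps^{1/2}$ and $\nabla\chi,\Gamma,\rho,\sigma\prec1$. The function $U_b:=L_1^{-1}(b-\E b)$ satisfies $U_b,\nabla U_b\prec\eps^{1/2}$. Moreover, $m_\eps+\bar q=m+\E b+O(\eps^{1/2})$.
\end{lemma}
\begin{proof}
We use the elementary bounds
\[
\int d(x,y)^{-j}d(y,z)^{-4}\,dy\lesssim\eps^{-1}d(x,z)^{-j},\qquad\int d(x,y)^{-j}d(y,z)^{-2}\,dy\prec d(x,z)^{1-j}
\]
for $j\in\{1,2\}$. The resolvent identity reads
\begin{equation}\label{e:resolvent}
\partial_zG(x,y)=-\eps^3\sum_e\partial_za_e\,\nabla G(x,e)\,\nabla G^z(e,y),
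\end{equation}
with a sum over the three edges attached to $z$. By Lemma~\ref{l:green},
\[
\partial_zG(x,y)\prec\eps^3d(x,z)^{-2}d(y,z)^{-2},\qquad q\prec\eps^{-1},\qquad\partial_zq(x)\prec\eps^3d(x,z)^{-4}.
\]
The last bound includes the changes of $\lambda(z)$ and $\eta(z)$.

The field $U_q:=L_1^{-1}q$ has mean zero, and $\partial_z\nabla^jU_q(x)\prec\eps^2d(x,z)^{-1-j}$ for $j\in\{0,1\}$. Hence \eqref{e:ES} gives $U_q\prec\eps^{1/2}$ and $\nabla U_q\prec1$. For every function $w$,
\[
\int qw=\int\nabla U_q\nabla w+\int U_qw.
\]
The choices $w=\nabla_xG(x,\cdot)$ and $w=G(x,\cdot)^2$ both satisfy $\nabla w\prec d(x,\cdot)^{-3}$ and $w\prec d(x,\cdot)^{-2}$. They show $\nabla\chi\prec1$ and $\rho\prec1$. The bounds on $\Gamma$ and $\sigma$ are now immediate.

By \eqref{e:resolvent},
\[
\partial_z\chi(x)=-\int G(x,y)\partial_zq(y)\,dy-\eps^3\sum_e\partial_za_e\,\nabla G(x,e)\,\nabla\chi^z(e).
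\]
Therefore $\partial_z\nabla^j\chi(x)\prec\eps^2d(x,z)^{-1-j}$ for $j\in\{0,1\}$. Translation invariance and $L_a1=1$ give $\E\chi(x)=\E\int\chi=-\E\int q=0$. Thus \eqref{e:ES} yields $\chi\prec\eps^{1/2}$.

We claim that
\begin{equation}\label{e:influence}
\partial_zb(x)\prec\eps^2d(x,z)^{-2}.
\end{equation}
If $d(x,z)\lesssim\eps$, this follows from $b\prec1$. Otherwise, $\lambda(x)$ and the conductances at $x$ do not change, and for $\Gamma$ the claim follows from the bound on $\partial_z\nabla\chi$. For the other two terms, we have
\begin{align*}
\partial_z\rho(x)&\prec\eps^3\int d(x,y)^{-2}d(y,z)^{-4}\,dy+\eps^2d(x,z)^{-2}\int d(x,y)^{-1}d(y,z)^{-2}\,dy,\\
\partial_z\sigma(x)&\prec\eps^3d(x,z)^{-3}+\eps^3d(x,z)^{-2}\int d(x,y)^{-2}d(y,z)^{-2}\,dy.
\end{align*}
This proves \eqref{e:influence}. It follows that $\partial_zU_b(x)$ and $\partial_z\nabla U_b(x)$ are $\prec\eps^2d(x,z)^{-1}$, and \eqref{e:ES} gives the bounds on $U_b$.

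Finally, translation invariance implies $\E\Gamma=\E\int a|\nabla\chi|^2=\E\langle q,L_a^{-1}q\rangle-\E\chi^2$. A comparison with \eqref{e:mass} shows $m_\eps+\bar q=m+\E b+\E\chi^2$.
\end{proof}

\section{Change of variables and continuum limit}\label{s:limit}
By the Borel--Cantelli lemma, the following holds almost surely. For every $\delta>0$ and all sufficiently small $\eps$, each bound $X\prec Y$ of Lemmas~\ref{l:green} and~\ref{l:corrector} is valid in the form $|X|\leq\eps^{-\delta}Y$ at all sites and edges. We fix such a realization. The notation $O(\eps^{s-})$ stands for a quantity that is uniformly $O(\eps^{s-\delta})$ for every $\delta>0$. Define
\[
h:=e^\chi,\qquad A_{xy}:=a_{xy}h(x)h(y),\qquad g:=\lambda h^4.
\]
Since $h=1+O(\eps^{1/2-})$, the results of Sections~\ref{s:scales}--\ref{s:cutoff} apply to $A$ and $g$ when $\eps$ is small.

\begin{lemma}\label{l:transform}
Under $\nu_\eps$, the field $\psi:=\phi/h$ has the law \eqref{e:infty} with $r=r_0+r_1$, where
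\[
r_0:=\tfrac12(m-1),\qquad\|r_1\|_\infty=O(\eps^{0-}),\qquad\|r_1\|_*=O(\eps^{1/4-}).
\]
\end{lemma}
\begin{proof}
Summation by parts gives
\[
\int a|\nabla(h\psi)|^2=\int A|\nabla\psi|^2+\int h\,(\nabla^*a\nabla h)\,\psi^2.
\]
Taylor's formula and $\nabla^*a\nabla\chi=-q-\chi$ show
\[
\frac{\nabla^*a\nabla h}{h}(x)=\eps^{-2}\sum_{y\sim x}a_{xy}\big(1-e^{\chi(y)-\chi(x)}\big)=-q(x)-\Gamma(x)+O(\eps^{1/2-}).
\]
Comparing \eqref{e:model} with \eqref{e:infty}, we find
\begin{equation}\label{e:r}
2r=h^2\big(m_\eps+\eps^{-1}\eta-q-\Gamma\big)-1+12gC_\infty(x,x)-2\gamma_\infty+O(\eps^{1/2-}).
\end{equation}

To evaluate the terms that contain $C_\infty=L_A^{-1}$, fix $x$ and set $G_x:=G(x,\cdot)$ and $\tilde G_x:=h(x)^2C_\infty(x,\cdot)$. These functions represent evaluation at $x$ for the bilinear forms $\EE_a:=\langle\cdot,L_a\cdot\rangle$ and $\tilde\EE:=h(x)^{-2}\langle\cdot,L_A\cdot\rangle$, respectively. The difference of the two forms is
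\[
\EE'(w,w'):=(\tilde\EE-\EE_a)(w,w')=\int a\,(e^\zeta-1)\nabla w\nabla w'+(h(x)^{-2}-1)\int ww',
\]
where $\zeta:=\chi(y)+\chi(y')-2\chi(x)$ on the edge $yy'$. The bounds on $\chi$ and $\nabla\chi$ give $|\zeta|\leq O(\eps^{0-})\min\{d(x,y),\eps^{1/2}\}$. Consequently,
\begin{equation}\label{e:zeta}
\int\zeta^2|\nabla G_x|^2\leq O(\eps^{0-})\int\min\{d(x,y)^2,\eps\}\,d(x,y)^{-4}\,dy=O(\eps^{1/2-}).
\end{equation}
The function $D:=\tilde G_x-G_x$ solves $\tilde\EE(D,\cdot)=-\EE'(G_x,\cdot)$. By \eqref{e:zeta} and $\|G_x\|_2\lesssim1$, this implies $\tilde\EE(D,D)=O(\eps^{1/2-})$, and hence $\|D\|_6=O(\eps^{1/4-})$. Since $\|G_x\|_3=O(\eps^{0-})$, we conclude that
\begin{equation}\label{e:sunset}
2\gamma_\infty(x)=\sigma(x)+O(\eps^{1/4-}).
\end{equation}
Furthermore, using \eqref{e:zeta} again,
\[
D(x)=\EE_a(G_x,D)=-\EE'(G_x,G_x)+\tilde\EE(D,D)=-\int a\zeta|\nabla G_x|^2+O(\eps^{1/2-}).
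\]
Test the equation for $G_x$ with $2(\chi-\chi(x))G_x$, which vanishes at $x$. This gives
\[
\int a\zeta|\nabla G_x|^2=-\int a\nabla\chi\,\nabla(G_x^2)-2\int(\chi-\chi(x))G_x^2=\int qG_x^2+O(\eps^{1/2-}).
\]
Therefore,
\begin{equation}\label{e:tadpole}
12g(x)C_\infty(x,x)=h(x)^2\big(12\lambda(x)G(x,x)-\rho(x)\big)+O(\eps^{1/2-}).
\end{equation}

Insert \eqref{e:sunset} and \eqref{e:tadpole} into \eqref{e:r}. By the definition of $q$, the random terms of order $\eps^{-1}$ cancel exactly. Lemma~\ref{l:corrector} then yields
\[
2r=h^2(m_\eps+\bar q-\Gamma-\rho)-1-\sigma+O(\eps^{1/4-})=m-1-(b-\E b)+O(\eps^{1/4-}).
\]
This proves the bound on $\|r_1\|_\infty$. The bound on $\|r_1\|_*$ follows from
\[
\Big|\int(b-\E b)w^2\Big|=\Big|\int\nabla U_b\nabla(w^2)+\int U_bw^2\Big|\leq O(\eps^{1/2-})\,\EE(w).\qedhere
\]
\end{proof}

\begin{theorem}\label{t:main}
Let $m\in\R$ and let $m_\eps$ be the deterministic number \eqref{e:mass}. There is a probability measure $\Phi^4_3(\bar a,\bar\lambda,m)$ on $H^{-2}(\T^3)$, which depends only on $\bar a$, $\bar\lambda$ and $m$, such that almost surely
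\[
\nu_\eps\to\Phi^4_3(\bar a,\bar\lambda,m)\quad\text{weakly as }\eps\to0.
\]
Almost surely, the Laplace transforms converge as well for all smooth test functions. In particular, the limit is that of the homogeneous lattice model with conductance $\bar a$ and coupling $\bar\lambda$.
\end{theorem}
\begin{proof}
Fix a realization as above for which, in addition, \eqref{e:hom} holds and $\lambda\to\bar\lambda$ weakly-$*$ in $L^\infty(\T^3)$. The latter is almost sure by the law of large numbers. Let $f\in L^2(\T^3)$, and let $f_\eps$ be $h$ times the cell average of $f$. Then $f_\eps\to f$ in $L^2(\T^3)$, and Lemma~\ref{l:transform} gives
\[
\Psi_\eps(f):=\log\int e^{\langle f,\phi\rangle}\,d\nu_\eps=\Psi_{\infty,r_0+r_1}(f_\eps).
\]
Choose $T:=\eps^{-1/24}$. We apply \eqref{e:cauchy} and then \eqref{e:massdep}, both with $\DD=O(\eps^{0-})$, and obtain
\[
|\Psi_\eps(f)-\Psi_{T,r_0}(f_\eps)|\leq O(\eps^{0-})\big(T^{-1/6}+T^3\eps^{1/4}\big)=O(\eps^{1/144-}),
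\]
uniformly for $f$ in bounded sets. The mass $r_0$ is bounded independently of $\eps$. For any fixed $T_0\geq2$, a second application of \eqref{e:cauchy} therefore yields
\begin{equation}\label{e:fixed}
|\Psi_\eps(f)-\Psi_{T_0,r_0}(f_\eps)|\leq O(\eps^{1/144-})+c\,(1+|m|+\|f\|_2)^MT_0^{-1/7}.
\end{equation}

Next we let $\eps\to0$ with $T_0$ fixed. Since $A/a\to1$ uniformly, \eqref{e:hom} also holds for $L_A^{-1}$. The operator $C_{T_0}$ is a continuous function of $L_A^{-1}$. Hence it converges strongly to
\[
\bar C_{T_0}:=(1-\bar a\Delta)^{-1}e^{-(1-\bar a\Delta)/T_0^2}.
\]
By Nash's continuity estimate \cite{SZ}, the kernels of $C_{T_0}$ are uniformly H\"older continuous on the lattice, so they converge uniformly. By Kolmogorov's criterion, the multilinear interpolants of $W_{T_0}$ then converge in law in $C(\T^3)$ to the Gaussian field with covariance $\bar C_{T_0}$.

Let $\bar V_{T_0}$ be the interaction formed with $\bar C_{T_0}$, $\bar\lambda$ and $r_0$. Because $g\to\bar\lambda$ weakly-$*$, we have $V_{T_0}(w_\eps)\to\bar V_{T_0}(w)$ whenever $w_\eps$ converges uniformly to a continuous $w$. Moreover, $V_{T_0}$ is bounded from below uniformly in $\eps$, and the variables $e^{\langle f_\eps,W_{T_0}\rangle}$ are uniformly integrable. It follows that $\Psi_{T_0,r_0}(f_\eps)$ converges to a limit $\bar\Psi_{T_0}(f)$, which is determined by $\bar a$, $\bar\lambda$, $m$, $T_0$ and $f$. Since $T_0$ is arbitrary in \eqref{e:fixed}, both limits in
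\[
\lim_{\eps\to0}\Psi_\eps(f)=\lim_{T_0\to\infty}\bar\Psi_{T_0}(f)
\]
exist and are equal.

It remains to prove tightness. Jensen's inequality gives $\ZZ_2(0)\geq1$. Together with the lower bound on $V_2$, this shows that $\Psi_{2,r_0}(f_\eps)$ is bounded from above uniformly for $\|f\|_2\leq1$. By \eqref{e:fixed}, the same is true of $\Psi_\eps(f)$ for small $\eps$. Hence $\int\langle f,\phi\rangle^2\,d\nu_\eps\leq c\|f\|_2^2$ with $c$ independent of $\eps$. Summing over Fourier modes bounds the second moment of $\|\phi\|_{H^{-7/4}}$, so $(\nu_\eps)$ is tight in $H^{-2}(\T^3)$. The limiting Laplace transform identifies all its limit points. The last assertion is the special case $a\equiv\bar a$, $\lambda\equiv\bar\lambda$, $\eta\equiv0$.
\end{proof}

\section{Consequences and examples}\label{s:examples}
Theorem~\ref{t:main} says that the large-scale law of the field is self-averaging. The same is true of its correlation functions.

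\begin{corollary}
Almost surely, for all smooth $f_1,\ldots,f_n$, the expectation of $\prod_i\langle f_i,\phi\rangle$ under $\nu_\eps$ converges to its expectation under $\Phi^4_3(\bar a,\bar\lambda,m)$. The averaged measures $\E\nu_\eps$ converge weakly to the same limit.
\end{corollary}
\begin{proof}
The first claim follows from weak convergence and the boundedness of the Laplace transforms. The second follows by dominated convergence.
\end{proof}

The counterterm \eqref{e:mass} has the leading part $-12\bar\lambda\,\E G(0,0)$, of order $\eps^{-1}$. It involves the diagonal of the expected Green's function and not that of the homogenized one. By Lemma~\ref{l:corrector}, the remaining terms are $O(\eps^{-\delta})$ for every $\delta>0$. The contributions of the disorder to these terms do not vanish in the limit. For example, let $a\equiv1$ and let $\lambda_z$ and $\eta_z$ be independent. Then $\eps G(0,0)$ tends to the value $g_0$ at the origin of the Green's function of $\Z^3$. Evaluating \eqref{e:mass} shows that $m_\eps$ exceeds the counterterm of the homogeneous model with coupling $\bar\lambda$ by
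\[
384\,g_0^3\operatorname{Var}(\lambda_0)+g_0\operatorname{Var}(\eta_0)+o(1).
\]

Our result does not conflict with the Harris criterion \cite{Har}, which predicts that disorder changes the critical behavior of three-dimensional Ising-type models. That prediction concerns the limit of large volume. Here the volume is fixed, and by \eqref{e:ES} the averages of the effective potential $q$ against smooth functions are of order $\eps^{1/2-}$. The infinite volume limit is not addressed by our argument, and neither are random masses of amplitude $\eps^{-3/2}$, which converge to white noise.

\end{document}
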